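\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\z}{\zeta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Cp}{cap}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Zero sets under non-radial growth]
{A description of the zero sets of analytic functions with non-radial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

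\begin{abstract}
We describe the zero sets of analytic functions on the unit disk with $\log|f|\le KM$, for every majorant $M$ that is
essentially constant on hyperbolic disks of fixed radius and essentially increasing along the radii. The description applies to
the non-radial classes of Borichev, Golinskii and Kupin, and to $M=(1-|z|)^{-p}$ for all $p>0$. We also determine all
Blaschke-type conditions valid in these classes. In particular, we improve the exponents in the Borichev--Golinskii--Kupin
theorem to the best possible ones.
\end{abstract}

\maketitle

\section*{Introduction and main results}

The zero sets of bounded analytic functions on the unit disk $\D$ are the sequences satisfying the Blaschke condition. Once
growth is allowed, the moduli of the zeros no longer suffice to decide the matter, and complete descriptions are rare. The case
$\log|f|=O(\log\frac{e}{1-|z|})$ was settled by Korenblum \cite{Ko}, and refined by Seip \cite{Se}. For
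$\log|f|=O((1-|z|)^{-p})$ with $p>1$, Shamoyan \cite{Sh}, following Linden \cite{Li}, proved that the zero sets are characterized by
a bound on the number of points in hyperbolic disks. This characterization breaks down for $p\le1$; see the survey \cite{CS}.

Spectral theory of non-self-adjoint operators leads to non-radial majorants, which were introduced in this context by Borichev,
Golinskii and Kupin \cite{BGK1,BGK2}. Let $Z(f)$ be the zero sequence of $f$, with multiplicities, let $m$ be the normalized
Lebesgue measure on the unit circle $\T$, and let $d(z,E)$ be the distance from $z$ to $E$. The Ahern--Clark type \cite{AC} of a
non-empty closed set $E\subset\T$ is
$$
\alpha(E):=\sup\{\alpha:\ m\{t\in\T: d(t,E)<x\}=O(x^\alpha),\ x\to+0\}\in[0,1].
$$
It equals $1$ if $E$ is finite. The main result of \cite{BGK2} (Theorems 0.1 and 0.3 there) is the following.

\begin{theoremA}
Let $E\subset\T$ be finite, $F\subset\T$ closed, $E\cap F=\emptyset$, and $p,q,r\ge0$. If $f$ is analytic on $\D$, $|f(0)|=1$, and
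\begin{equation}\label{growA}
\log|f(z)|\le\frac{K}{(1-|z|)^p}\,\frac{d^r(z,E)}{d^q(z,F)},\qquad z\in\D,
\end{equation}
then for every $\ep>0$
\begin{equation}\label{btcA}
\sum_{\z\in Z(f)}(1-|\z|)^{p+1+\ep}\,\frac{d^{(q-\alpha(F)+\ep)_+}(\z,F)}{d^{\min(p,r)}(\z,E)}\le C(E,F,p,q,r,\ep)\, K.
\end{equation}
\end{theoremA}

For $p=0$ and growth near closed sets, Favorov and Golinskii \cite{FG1,FG2,FG3} found Blaschke-type conditions of optimal order.
Shamoyan and Rodikova \cite{SR} described the zero sets when growth is allowed only near finitely many points. Amar
\cite{Am1,Am2} derived conditions of the type \eqref{btcA} from Green's formula. There are also criteria of a less explicit
kind. Luecking's criterion \cite{Lu} for radial classes asks for the existence of a harmonic majorant. The criteria of Khabibullin
\cite{Kh1,Kh2,KK} apply to very general majorants, and require testing against all Jensen or representing measures, or against
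large families of subharmonic functions. To our knowledge, no explicit description of the zero sets has been available for the
classes \eqref{growA} in general, or even for $q=r=0$, $0<p\le1$.

\medskip

We give such a description. A continuous function $M:\D\to(0,\infty)$ is called an \emph{admissible majorant} if, for some $A\ge1$,
\begin{align}
&A^{-1}M(z)\le M(w)\le AM(z), && |z-w|\le\tfrac12(1-|z|), \tag{M1}\label{M1}\\
&M(sz)\le AM(z), && z\in\D,\quad 0\le s\le1. \tag{M2}\label{M2}
\end{align}
For $K>0$, let $\cA_K(M)$ be the set of analytic functions $f$ on $\D$ with $|f(0)|=1$ and $\log|f|\le KM$. The majorant in
\eqref{growA} becomes admissible after adding $1$, and this does not affect the zero sets (Lemma \ref{power}).

Let $P(z,t)=(1-|z|^2)/|t-z|^2$, and let $P[\rho]$ be the Poisson integral of $\rho$. If $S$ is a finite sequence in $\D$ and $B_S$
is the Blaschke product with these zeros, then $|B_S'(t)|=\sum_{\z\in S}P(\z,t)$ on $\T$. For Borel functions $\rho:\T\to(0,1]$ and
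finite non-empty $S\subset\D$ put
\begin{gather*}
\cE(\rho):=\int_\T M\bigl((1-\rho(t))t\bigr)\,dm(t),\\
\Cp_M(S):=\inf\{\cE(\rho):\ P[\rho](\z)\le1-|\z|\ \text{ for all }\z\in S\}.
\end{gather*}
The capacity of the empty set is $0$, and that of an infinite set is the supremum of the capacities of its finite subsets.

\begin{theorem}\label{th1}
Let $M$ be an admissible majorant, $K>0$, and let $Z$ be a sequence in $\D\setminus\{0\}$, repetitions being allowed. Each of the
following statements implies the other two with $K$ replaced by $C_1K$, where $C_1=C_1(A)$.
\begin{itemize}
\item[(i)] $Z=Z(f)$ for some $f\in\cA_K(M)$.
\item[(ii)] For every finite subsequence $S$ of $Z$,
$$
\sum_{\z\in S}\log\frac1{|\z|}\le\int_\T\ \inf_{0<y\le1}\Bigl\{KM\bigl((1-y)t\bigr)+y\,|B_S'(t)|\Bigr\}\,dm(t).
$$
\item[(iii)] For every finite subsequence $S$ of $Z$,
$$
\sum_{\z\in S}\log\frac1{|\z|}\le K\Cp_M(S).
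$$
\end{itemize}
\end{theorem}

In particular, every subsequence of a zero set is a zero set. For radial power growth, condition (ii) takes a simple form.

\begin{corollary}\label{radial}
Let $p>0$. A sequence $Z$ in $\D\setminus\{0\}$ is the zero sequence of an analytic function with $\log|f(z)|\le K(1-|z|)^{-p}$ for
some $K$ if and only if there is a constant $C$ such that
\begin{equation}\label{rad}
\sum_{\z\in S}(1-|\z|)\le C\int_\T|B_S'|^{\frac{p}{p+1}}\,dm
\end{equation}
for all finite subsequences $S$ of $Z$.
\end{corollary}

Our second result lists all Blaschke-type conditions that hold in $\cA_K(M)$. For a function $\phi:\D\setminus\{0\}\to[0,\infty)$ put
$$
\|\phi\|_M:=\int_0^\infty\Cp_M\{\phi>\la\}\,d\la .
$$
We write $m_2$ for the area measure.

\begin{theorem}\label{th2}
Let $M$ be an admissible majorant.
\begin{itemize}
\item[(a)] Let $C_\phi\in[0,\infty]$ be the least constant such that
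$$
\sum_{\z\in Z(f)}\phi(\z)\log\frac1{|\z|}\le C_\phi K\qquad\text{for all } K>0,\ f\in\cA_K(M).
$$
Then $C_2^{-1}\|\phi\|_M\le C_\phi\le C_2\|\phi\|_M$, where $C_2=C_2(A)$.
\item[(b)] If $\|\phi\|_M=\infty$ and $\phi$ is bounded in each disk $|z|\le s<1$, then $\sum_{\z\in Z(f)}\phi(\z)(1-|\z|)=\infty$
for some $K$ and some $f\in\cA_K(M)$.
\item[(c)] If $(1-|z|)^\delta/\phi(z)$ is an admissible majorant for some $\delta>0$, then
$$
\|\phi\|_M\asymp\int_\D\frac{\phi(z)M(z)}{1-|z|}\,dm_2(z),
$$
with constants depending only on $\delta$ and the two constants of admissibility.
\end{itemize}
\end{theorem}

For example, the zeros lying in a set $X\subset\D$ satisfy the Blaschke condition for all $K$ and all $f\in\cA_K(M)$ exactly when
$\Cp_M(X)<\infty$.

We now return to power weights. Let $E_1,\dots,E_\nu$ be pairwise disjoint non-empty closed subsets of $\T$ whose union is not $\T$,
and let $r_j,a,b_j\in\R$. Consider the analytic functions with $|f(0)|=1$ and
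\begin{equation}\label{grow}
\log|f(z)|\le KM_0(z),\qquad M_0(z):=\frac1{(1-|z|)^p}\prod_{j=1}^\nu d^{r_j}(z,E_j).
\end{equation}
We ask whether, with a constant $C$ independent of $f$ and $K$,
\begin{equation}\label{btc}
\sum_{\z\in Z(f)}\frac{(1-|\z|)^{a+1}}{\prod_{j=1}^\nu d^{b_j}(\z,E_j)}\le CK.
\end{equation}

\begin{theorem}\label{th3}
Let $p>0$.
\begin{itemize}
\item[(a)] If $a>0$ and $b_j<a$ for all $j$, then \eqref{btc} holds if and only if
\begin{equation}\label{test}
\int_\D(1-|z|)^{a-p-1}\prod_{j=1}^\nu d^{r_j-b_j}(z,E_j)\,dm_2(z)<\infty.
\end{equation}
\item[(b)] For every $\ep>0$, \eqref{btc} holds with $a=p+\ep$ and $b_j=\min(p,r_j+\alpha(E_j))$. If any one of these $b_j$ is
increased, then \eqref{btc} fails for all small $\ep$.
\item[(c)] If the sets $E_j$ are finite, then \eqref{btc} holds if and only if
$$
a>p,\qquad b_j\le a,\qquad b_j<a-p+r_j+1,\qquad j=1,\dots,\nu.
$$
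\end{itemize}
Whenever \eqref{btc} fails, the series diverges for some function satisfying \eqref{grow}.
\end{theorem}

Thus, for $p>0$ and arbitrary disjoint closed sets $E$ and $F$, condition \eqref{growA} implies
\begin{equation}\label{new}
\sum_{\z\in Z(f)}(1-|\z|)^{p+1+\ep}\,\frac{d^{\max(q-\alpha(F),-p)}(\z,F)}{d^{\min(p,r+\alpha(E))}(\z,E)}\le CK,
\end{equation}
and the exponents are optimal for each pair $E,F$. For finite $E$, the exponent $\min(p,r)$ in \eqref{btcA} is replaced by
$\min(p,r+1)$. The exponent at $F$ loses the $\ep$ and may be negative. For a single point and $0<p<r_1+1$, the sufficiency in (c)
can also be read off from \cite[Theorem 4.2]{BGK2}.

\begin{remark}
The main point is the implication (iii)$\Rightarrow$(i). It starts from the duality with representing measures, as in \cite{Kh1},
and uses the canonical factors of Djrbashian, Naftalevich and Tsuji \cite{Ts}. The new ingredient is Proposition \ref{key}, which
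reduces arbitrary representing measures to the test functions $\rho$. It is an analog of the capacitary strong type inequalities
of nonlinear potential theory \cite[Ch.~7]{AH}. In the opposite direction we follow the general scheme of \cite{FG1,FG3}: Jensen's
formula in subdomains, then integration over level sets. Our results determine the least possible $K$ only up to a constant
factor, and we make no claim about majorants violating \eqref{M1} or \eqref{M2}.
\end{remark}

Section \ref{s1} contains the preliminaries and the necessary condition. The capacitary inequality is proved in Section \ref{s2},
and the three theorems in Section \ref{s3}. Section \ref{s4} treats radial growth and the half-plane.

The letters $C$, $c$ denote positive constants that may change from line to line. Until Subsection \ref{s33} they depend only on
$A$. We write $u\asymp v$ for $cv\le u\le Cv$, and $\Cp$ for $\Cp_M$.

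\section{Majorants, capacity and level domains}\label{s1}

We write points of $\D$ as $z=(1-y)t$ with $t\in\T$, $0<y\le1$, and put $M(t,y):=M((1-y)t)$. For $z=(1-y)t$ and $z'=(1-y')t'$,
\begin{equation}\label{geom}
|1-\bar zz'|\asymp y+y'+|t-t'|,\qquad P(z,t')\asymp\frac{y}{(y+|t-t'|)^2}.
\end{equation}
Let $I(t,y):=\{t'\in\T:|t'-t|\le y\}$, and $I(z):=I(t,y)$ for $z=(1-y)t$, where $t=1$ if $z=0$. Then $m(I(z))\asymp y$, and
$P(z,\cdot)\ge1/(4y)$ on $I(z)$.

Put $N:=\log_2A$ and $D:=\min(1,y+y'+|t-t'|)$. By \eqref{M1}, $M(t,y)\le C(D/y)^NM(t,D)$ and $M(t,D)\le CM(t',D)$. By \eqref{M2},
$M(t',D)\le AM(t',y')$. Hence
\begin{equation}\label{major}
M(t,y)\le C\Bigl(\frac{y+y'+|t-t'|}{y}\Bigr)^NM(t',y').
\end{equation}
In particular, $\cE(\rho/L)\le CL^N\cE(\rho)$ for $L\ge1$, so that
\begin{equation}\label{scale}
P[\rho](\z)\le L(1-|\z|)\ \text{ on }X\quad\Longrightarrow\quad\Cp(X)\le CL^N\cE(\rho).
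\end{equation}
Also, $\Cp(X)\ge M(0)/A$ for every non-empty $X$, by \eqref{M2}.

\begin{lemma}\label{local}
If $P[\rho](z)\le2(1-|z|)$, then
\begin{equation}\label{loc}
\int_{I(z)}M(t,\rho(t))\,dm(t)\ge c\,(1-|z|)M(z).
\end{equation}
Consequently, if the arcs $I(z_k)$ cover each point of $\T$ at most $L$ times, then
\begin{equation}\label{lower}
\Cp\{z_k\}\ge\frac cL\sum_k(1-|z_k|)M(z_k).
\end{equation}
\end{lemma}

\begin{proof}
Let $y=1-|z|$. We have $\int_{I(z)}\rho\,dm\le8y^2$, so $\rho\le Cy$ on at least half of $I(z)$. At such points
$M(z)\le CM(t,\rho(t))$ by \eqref{major}. This proves \eqref{loc}. Summing over finite subsets of $\{z_k\}$ gives \eqref{lower}.
\end{proof}

The following elementary lemma is used in both directions of Theorem \ref{th1}. A tilde denotes the harmonic conjugate vanishing
at the origin.

\begin{lemma}\label{level}
Let $H$ be harmonic on $\D$, $\inf H>0$, and $\Omega_H:=\{z\in\D:H(z)<\log(1/|z|)\}$. Then $\chi(z):=ze^{H(z)+i\tilde H(z)}$ maps
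$\Omega_H$ conformally onto $\D$, and
\begin{equation}\label{area}
m_2(\D\setminus\Omega_H)\le2\pi H(0).
\end{equation}
\end{lemma}

\begin{proof}
The set $\Omega_H=\{|\chi|<1\}$ is relatively compact in $\D$, so $\chi$ maps each of its components properly onto $\D$. As $\chi$ has
just one zero, which is simple, there is one component and the degree is one. Therefore
$$
m_2(\Omega_H)=\int_\D|(\chi^{-1})'|^2dm_2\ge\pi|\chi'(0)|^{-2}=\pi e^{-2H(0)}\ge\pi-2\pi H(0).\qedhere
$$
\end{proof}

\begin{proposition}\label{nec}
For every $f\in\cA_K(M)$ and every Borel function $\rho:\T\to(0,1]$,
$$
\sum_{\z\in Z(f)}\Bigl(\log\frac1{|\z|}-P[\rho](\z)\Bigr)_+\le CK\cE(\rho).
$$
\end{proposition}

\begin{proof}
We may assume that $\cE(\rho)<\infty$. Let $h$ be the Poisson integral of $M(t,\rho(t))$, so that $h(0)=\cE(\rho)$. Let
$H=P[\rho]+\ep$ with $\ep>0$. For $z\in\Omega_H$,
$$
P[\rho](z)\le\min\bigl(1,\log(1/|z|)\bigr)\le2(1-|z|).
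$$
Hence $M\le Ch$ on $\Omega_H$, by \eqref{loc}. So $f\exp(-CK(h+i\tilde h))$ is bounded by $1$ on $\Omega_H$. Jensen's formula for
its composition with $\chi^{-1}$ yields
$$
\sum_{\z\in Z(f)\cap\Omega_H}\Bigl(\log\frac1{|\z|}-H(\z)\Bigr)\le CKh(0).
$$
It remains to let $\ep\to0$.
\end{proof}

\section{A capacitary inequality for representing measures}\label{s2}

Let $\cR$ be the set of probability measures $\sigma$ with compact support in $\D$ such that $\int h\,d\sigma=h(0)$ for all harmonic
polynomials $h$, and hence for all harmonic functions on $\D$. For an integer $l\ge2$ and $w\in\D$ put
\begin{equation}\label{kernel}
k_\z(w):=\Bigl|\frac{1-|\z|^2}{1-\bar\z w}\Bigr|^l\quad\text{if }\ \tfrac12\le|\z|<1,\qquad
k_\z(w):=\log\frac1{|\z|}\quad\text{if }\ 0<|\z|<\tfrac12.
\end{equation}
Define $\phi_\sigma$ by
$$
\phi_\sigma(\z)\log\frac1{|\z|}=\int k_\z\,d\sigma .
$$

\begin{proposition}\label{key}
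There is $l=l(A)$ such that $\|\phi_\sigma\|_M\le C\int M\,d\sigma$ for all $\sigma\in\cR$.
\end{proposition}

\subsection{Truncated Poisson integrals}

Fix the least positive integer $n$ with $2n-1\ge N$. Let $\sigma\in\cR$ and $d\tau(w):=(1-|w|^2)\,d\sigma(w)$. For $t\in\T$ and $y>0$
write $L=L(t,y,w):=(y^2+|t-w|^2)^{1/2}$, and put
\begin{align*}
\Psi(t,y)&:=\int P(w,t)\,\frac{y^{2n}}{L^{2n}}\,d\sigma(w),\\
\Theta(t,y)&:=y\,\frac{\partial\Psi}{\partial y}(t,y)=2n\int\frac{y^{2n}}{L^{2n+2}}\,d\tau(w).
\end{align*}
The function $\Psi$ is a smoothed version of the integral in Carleman's formula. Since $\int P(w,t)\,d\sigma(w)=1$, we have
$0<\Psi<1$ and $\Psi(t,1)\ge5^{-n}$. Moreover, $\Psi$ is strictly increasing in $y$ and tends to $0$ as $y\to0$, uniformly in $t$.

A prime will denote differentiation with respect to $\arg t$. Directly from the definitions,
\begin{gather}
\Theta\le2n\Psi,\qquad\Psi(t,2y)\le4^n\Psi(t,y),\label{dbl}\\
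y|\Theta'|\le C\Theta,\qquad\Theta(t,y)\asymp\Theta(t_0,y)\quad\text{for }|t-t_0|\le4y.\label{harn}
\end{gather}
The representing property enters through the estimate
\begin{equation}\label{high}
y^{2n}\,|\Psi^{(2n)}(t,y)|\le C\Theta(t,y),\qquad0<y\le1.
\end{equation}
To prove it, use $\int P(w,t)\,d\sigma(w)=1$ and $1-y^2/L^2=|t-w|^2/L^2$ to write
$$
1-\Psi(t,y)=\sum_{j=0}^{n-1}\int\frac{y^{2j}}{L^{2j+2}}\,d\tau(w).
$$
We have $|(L^2)'|\le2L$, $|(L^2)^{(k)}|\le2$ for $k\ge2$, and $L\le3$. So $|(L^2)^{(k)}|\le CL^{2-k}$ for $1\le k\le2n$. Therefore the
derivative of order $2n$ of $y^{2j}L^{-2j-2}$ is bounded by $Cy^{2j}L^{-2j-2-2n}\le CL^{-2n-2}$, which gives \eqref{high}.

Next, put
$$
U(t,y):=\max_{I(t,y)}\Psi(\cdot,y).
$$
This function is continuous and strictly increasing in $y$, $U(t,0+)=0$, and
\begin{equation}\label{shift}
U(t,y)\le U(t_0,y+|t-t_0|).
\end{equation}

\begin{lemma}\label{remez}
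Let $t_0\in\T$ and $0<y\le1$. Then
\begin{itemize}
\item[(a)] $\Psi(\cdot,y)\ge cU(t_0,y)$ on at least half of the arc $I(t_0,y/2)$;
\item[(b)] $\Psi(\cdot,y)+y|\Psi'(\cdot,y)|\le CU(t_0,y)$ on $I(t_0,2y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Parametrize $J=I(t_0,2y)$ by $t=t_0e^{i\theta}$. Let $Q$ be the Taylor polynomial of degree $2n-1$ of $\Psi(t_0e^{i\theta},y)$ at
$\theta=0$, and let $\mu$ be a median of $\Psi(\cdot,y)$ on $I(t_0,y/2)$. By \eqref{dbl}--\eqref{high}, on $J$ we have
$$
|\Psi-Q|+y|\Psi'-Q'|\le C\Theta(t_0,y)\le C\min_J\Psi(\cdot,y)\le C\mu.
$$
So $|Q|\le C\mu$ on half of $I(t_0,y/2)$, which is a fixed proportion of $J$. By the Remez and Markov inequalities
\cite[Section 5.1]{BE}, a polynomial of bounded degree that is bounded by $1$ on a fixed proportion of an interval $J$ satisfies
$|Q|+|J||Q'|\le C$ on $J$. Hence $\Psi+y|\Psi'|\le C\mu$ on $J$. In particular, $U(t_0,y)\le C\mu$, which is (a). Since
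$\mu\le U(t_0,y)$, we also get (b).
\end{proof}

By (b) and \eqref{dbl}, $U(t,2y)\le CU(t,y)$ for $y\le1$. For $y\ge1$ this holds because $5^{-n}\le U\le1$. Thus there is
$\kappa=\kappa(n)>0$ such that
\begin{equation}\label{kappa}
U(t,y_2)\le C(y_2/y_1)^\kappa\,U(t,y_1),\qquad0<y_1\le y_2.
\end{equation}
We fix $l$ as the least integer with $l\ge2n+\kappa+2$.

Put $\gamma:=5^{-n}$. For $0<\la\le\gamma$, define $\rho_\la:\T\to(0,1]$ by
$$
U(t,\rho_\la(t))=\la.
$$
By \eqref{shift}, $|\rho_\la(t)-\rho_\la(t_0)|\le|t-t_0|$.

\subsection{Proof of Proposition \ref{key}}

We show that $\phi_\sigma$ is dominated by $U$, that the functions $\rho_\la$ have the right energy on average, and that they can be
used to estimate the capacities of the level sets of $U$.

\step1 \emph{If $\z=(1-y)t_0$ and $y\le1/2$, then $\phi_\sigma(\z)\le CU(t_0,y)$.}

Let $w\in\D$ and $t\in I(w)$. By \eqref{geom}, both $y+|t-t_0|$ and $L(t,y,w)$ are at most $C|1-\bar\z w|$. Also
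$y\le|1-\bar\z w|$ and $\int_{I(w)}P(w,t)\,dm(t)\ge c$. By the choice of $l$,
$$
k_\z(w)\le C\int_\T\Bigl(\frac y{y+|t-t_0|}\Bigr)^{\kappa+2}P(w,t)\,\frac{y^{2n}}{L^{2n}}\,dm(t).
$$
We integrate against $\sigma$. By \eqref{kappa},
$$
\Psi(t,y)\le U(t_0,y+|t-t_0|)\le C\Bigl(\frac{y+|t-t_0|}y\Bigr)^\kappa U(t_0,y).
$$
It follows that $\int k_\z\,d\sigma\le CyU(t_0,y)$, as required.

\step2 \emph{We have}
\begin{equation}\label{energy}
\int_0^\gamma\cE(\rho_\la)\,d\la\le C\int M\,d\sigma.
\end{equation}

Fix $\la$ and $t_0$, and let $y=\rho_\la(t_0)$. On the arc $I(t_0,y/2)$ we have $y/2\le\rho_\la\le3y/2$, so
$M(t,\rho_\la(t))\asymp M(t_0,y)$ there. By Lemma \ref{remez}(a) and \eqref{dbl}, at least half of this arc lies in the set
$$
G_\la:=\{t\in\T:\Psi(t,\rho_\la(t))\ge c_1\la\},
$$
where $c_1\in(0,1)$ is a suitable constant. Finitely many such arcs cover $\T$ with multiplicity at most two. Hence
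$$
\cE(\rho_\la)\le C\int_{G_\la}M(t,\rho_\la(t))\,dm(t).
$$
Define $y_\la(t)\in(0,1]$ by $\Psi(t,y_\la(t))=c_1\la$. On $G_\la$ we have $y_\la\le\rho_\la$, so $\cE(\rho_\la)\le C\cE(y_\la)$ by
\eqref{M2}. For fixed $t$, the change of variable $c_1\la=\Psi(t,y)$ gives
$$
\int_0^\gamma\cE(\rho_\la)\,d\la\le C\int_\T\int_0^1M(t,y)\,\Theta(t,y)\,\frac{dy}y\,dm(t).
$$
By \eqref{major}, $M(t,y)\le C(L/y)^NM(w)$ for every $w\in\D$. Since $2n-1\ge N$,
$$
\int_0^1\Bigl(\frac Ly\Bigr)^N\frac{y^{2n-1}}{L^{2n+2}}\,dy\le\int_0^\infty\frac{dy}{L^3}=\frac1{|t-w|^2}.
$$
So the double integral is at most $C\iint M(w)P(w,t)\,dm(t)\,d\sigma(w)=C\int M\,d\sigma$.

\medskip
In the next three steps $t_0\in\T$ is fixed. For $0<y\le1/2$ we write
$$
J_y:=I(t_0,y),\qquad u(y):=U(t_0,y),\qquad\eta(y):=\Theta(t_0,y)+y\max_{J_y}|\Psi'(\cdot,y)|.
$$

\step3 \emph{For $0<s\le1/2$,}
\begin{equation}\label{sum}
\int_0^s\eta(y)\,\frac{dy}y\le Cu(s).
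\end{equation}

The first term of $\eta$ contributes $\Psi(t_0,s)\le u(s)$. For $y\le s$ and $t\in J_y$, Lemma \ref{remez}(b) and \eqref{harn} give
$$
|\Psi'(t,y)|\le|\Psi'(t,s)|+\int_y^s|\Theta'(t,v)|\,\frac{dv}v\le\frac{Cu(s)}s+C\int_y^s\Theta(t_0,v)\,\frac{dv}{v^2}.
$$
The integral of the right-hand side over $0<y<s$ is $Cu(s)+C\Psi(t_0,s)\le Cu(s)$.

\step4 \emph{For $0<y\le1/2$,}
\begin{equation}\label{hull}
\int_{J_y}\rho_{\gamma u(y)}\,dm\le Cy^2\,\frac{\eta(y)}{u(y)}.
\end{equation}

Write $\Lambda=u(y)$ and $\rho=\rho_{\gamma\Lambda}$. By \eqref{shift}, $U(t,2y)\ge\Lambda$ on $J_y$, so $\rho\le2y$ there. This proves
\eqref{hull} unless $\eta(y)<c_2\Lambda$, where $c_2$ is a small constant to be chosen. Assume the latter inequality.

The maximum of $\Psi(\cdot,y)$ on $J_y$ is $\Lambda$, and its oscillation is at most $\pi\eta(y)$. So, for small $c_2$, we have
$\Psi(\cdot,y)\ge\Lambda/2$ on $J_y$. In particular, $\rho<y$ on $J_y$. Let $t\in J_y$, $0<s<\rho(t)$, and $z=(1-s)t$. Then
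$\Psi(t,s)\le\gamma\Lambda\le\Lambda/4$, whence
$$
\frac\Lambda4\le\Psi(t,y)-\Psi(t,s)=2n\int\biggl(\int_s^y\frac{v^{2n-1}\,dv}{(v^2+|t-w|^2)^{n+1}}\biggr)d\tau(w).
$$
Let $V=\{w:|w-t_0|\le2y\}$. Outside $V$ we have $|t-w|\ge|t_0-w|/2$. So these $w$ contribute at most $C\Theta(t_0,y)$, which is at
most $\Lambda/8$ if $c_2$ is small. For $w\in V$ the inner integral does not exceed
$$
\int_s^\infty\frac{v\,dv}{(v^2+|t-w|^2)^2}=\frac1{2(s^2+|t-w|^2)}\le\frac1{|1-\bar wz|^2}.
$$
Thus $\int_V|1-\bar wz|^{-2}d\tau(w)\ge\Lambda/(16n)$. The function
$$
H(z):=\frac{32n}\Lambda\int_V\frac{1-|wz|^2}{|1-\bar wz|^2}\,d\tau(w)
$$
is harmonic on $\D$, and $\inf H>0$. At all the points $z=(1-s)t$ considered above, $H(z)\ge2s\ge\log(1/|z|)$. These points
therefore lie outside $\Omega_H$. They fill a set of area at least $\pi\int_{J_y}\rho\,dm$. By \eqref{area},
$$
\int_{J_y}\rho\,dm\le2H(0)=\frac{64n\,\tau(V)}\Lambda\le\frac{Cy^2\,\Theta(t_0,y)}\Lambda,
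$$
and \eqref{hull} follows.

\step5 \emph{If $\z=(1-y_0)t_0$, $y_0\le1/2$, and $U(t_0,y_0)>\la>0$, then $P[\rho_{\gamma\la}](\z)\le Cy_0$.}

For $y_0\le y\le1/2$ we have $u(y)>\la$, and \eqref{kappa} implies
$$
\rho_{\gamma\la}\le C\bigl(\la/u(y)\bigr)^{1/\kappa}\rho_{\gamma u(y)}.
$$
By \eqref{geom}, $P(\z,t)\le Cy_0\int_{\max(y_0,|t-t_0|)}^\infty y^{-3}dy$. We use \eqref{hull} for $y\le1/2$, and
$\rho_{\gamma\la}\le1$ for $y>1/2$. This gives
$$
\frac{P[\rho_{\gamma\la}](\z)}{y_0}\le C+C\int_{y_0}^{1/2}\Bigl(\frac\la{u(y)}\Bigr)^{1/\kappa}\frac{\eta(y)}{u(y)}\,\frac{dy}y.
$$
By \eqref{sum}, the interval on which $2^i\la<u(y)\le2^{i+1}\la$ contributes at most $C2^{-i/\kappa}$. Summation over $i\ge0$ proves
the claim.

\medskip
To finish, put $\Phi((1-y)t):=U(t,y)$ for $y\le1/2$, and $\Phi(\z):=1$ for $|\z|<1/2$. Then $\Phi\le1$, and $\phi_\sigma\le C\Phi$ by
Step 1. For $0<\la<1$ we have $P[\rho_{\gamma\la}](\z)\le C(1-|\z|)$ on $\{\Phi>\la\}$. This is Step 5 if $|\z|\ge1/2$, and is trivial
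otherwise. By \eqref{scale} and \eqref{energy},
$$
\|\phi_\sigma\|_M\le C\int_0^1\Cp\{\Phi>\la\}\,d\la\le C\int_0^1\cE(\rho_{\gamma\la})\,d\la\le C\int M\,d\sigma.
$$
The proposition is proved. \hfill$\Box$

\section{Proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}}\label{s3}

\subsection{Zero sets}

The duality argument is isolated in the next lemma.

\begin{lemma}\label{dual}
Let $Z$ be a sequence in $\D\setminus\{0\}$ such that
\begin{equation}\label{dualc}
\sum_{\z\in Z}\int k_\z\,d\sigma\le K\int M\,d\sigma,\qquad\sigma\in\cR.
\end{equation}
Then $Z=Z(f)$ for some $f\in\cA_{C_3K}(M)$, where $C_3=C_3(A)$.
\end{lemma}

\begin{proof}
Taking $\sigma=\delta_0$, we see that $Z$ does not accumulate in $\D$. For each $\z$ we construct an analytic function $e_\z$ on $\D$
whose only zero is a simple one at $\z$, and such that
$$
|e_\z(0)|=1,\qquad\log|e_\z|\le C_3k_\z.
$$
For $|\z|<1/2$ take the Blaschke factor divided by $|\z|$. For $|\z|\ge1/2$ take $e_\z=W(X)/W(X(0))$, where
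$$
X(z)=\frac{1-|\z|^2}{1-\bar\z z},\qquad W(X)=(1-X)\exp\sum_{j=1}^{l-1}\frac{X^j}j.
$$
Here $|X|\le2$ and $X(0)\le\min(3/4,2|X(z)|)$. The bound follows because $\log|W(X)|\le C|X|^l$ for $|X|\le2$, and
$\log|W(X)|\ge-C|X|^l$ for $|X|\le3/4$.

Let $Q_j=\{|z|\le1-1/j\}$, $S_j=Z\cap Q_j$, and $g_j=KM-\sum_{\z\in S_j}k_\z$. We claim that there is a real harmonic polynomial
$h_j$ with $h_j(0)=0$ and $h_j<g_j+1/j$ on $Q_j$. Suppose not. Then the space of real harmonic polynomials vanishing at $0$ is
disjoint from the open convex set $\{v\in C(Q_j):v<g_j+1/j\}$. By the Hahn--Banach theorem, some non-zero real measure $\sigma$ on
$Q_j$ annihilates the space and is non-positive on the set. Such a measure is positive, so after normalization $\sigma\in\cR$. But
$\int g_j\,d\sigma\le-1/j$, contrary to \eqref{dualc}.

The functions $f_j=e^{C_3(h_j+i\tilde h_j)}\prod_{\z\in S_j}e_\z$ satisfy $|f_j(0)|=1$, $Z(f_j)=S_j$, and
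$\log|f_j|\le C_3(KM+1/j)$ on $Q_j$. A subsequence converges locally uniformly to some $f\in\cA_{C_3K}(M)$. By Hurwitz's theorem,
$Z(f)=Z$.
\end{proof}

We shall also use the following consequence of condition (iii). For every $\phi\ge0$,
\begin{equation}\label{cake}
\sum_{\z\in Z}\phi(\z)\log\frac1{|\z|}=\int_0^\infty\sum_{\z\in Z:\ \phi(\z)>\la}\log\frac1{|\z|}\ d\la\le K\|\phi\|_M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
(i)$\Rightarrow$(ii). By Proposition \ref{nec}, for every $\rho$,
$$
\sum_{\z\in S}\log\frac1{|\z|}\le\int_\T\bigl\{CKM(t,\rho(t))+\rho(t)|B_S'(t)|\bigr\}\,dm(t).
$$
Enumerate the rationals in $(0,1]$, and let $\rho(t)$ be the first one for which the integrand is within $\ep$ of its infimum. This
is a Borel function. Now let $\ep\to0$.

(ii)$\Rightarrow$(iii). Suppose that $P[\rho](\z)\le1-|\z|$ on $S$. Taking $y=\rho(t)/2$ in (ii), we obtain
$$
\sum_{\z\in S}\log\frac1{|\z|}\le K\cE(\rho/2)+\frac12\sum_{\z\in S}P[\rho](\z)\le CK\cE(\rho)+\frac12\sum_{\z\in S}\log\frac1{|\z|}.
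$$

(iii)$\Rightarrow$(i). By \eqref{cake} with $\phi=\phi_\sigma$ and Proposition \ref{key}, condition \eqref{dualc} holds with $CK$ in
place of $K$. It remains to apply Lemma \ref{dual}.
\end{proof}

\subsection{Blaschke-type conditions}

\begin{proof}[Proof of Theorem \ref{th2}\,{\rm(a)}]
The bound $C_\phi\le C\|\phi\|_M$ follows from Theorem \ref{th1} and \eqref{cake}. For the converse, assume that $C_\phi<\infty$ and
take $L>C_3C_\phi$. Let $S$ be a finite set on which $\omega(\z):=\phi(\z)\log(1/|\z|)$ is positive. The set
$$
\mathcal C:=\Bigl\{\Bigl(\frac{\int k_\z\,d\sigma}{\int M\,d\sigma}\Bigr)_{\z\in S}:\ \sigma\in\cR\Bigr\}\subset\R^S
$$
is convex. Indeed, it is a linear image of the convex set of those positive multiples of measures in $\cR$ which give $M$ integral
one.

We claim that $\mathcal C$ meets the orthant $\{x:x_\z>\omega(\z)/L,\ \z\in S\}$. Otherwise there are numbers $\mu_\z\ge0$, not all
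zero, such that
$$
\sum_{\z\in S}\mu_\z x_\z\le K_0:=\frac1L\sum_{\z\in S}\mu_\z\omega(\z),\qquad x\in\mathcal C.
$$
For $s>0$, the points $\z\in S$ taken with multiplicities $\lfloor s\mu_\z\rfloor$ then satisfy \eqref{dualc} with $K=sK_0$. By Lemma
\ref{dual}, $\sum_\z\lfloor s\mu_\z\rfloor\omega(\z)\le C_\phi C_3sK_0$. Letting $s\to\infty$, we get $L\le C_3C_\phi$, a contradiction.

So $\phi\le L\phi_\sigma/\int M\,d\sigma$ on $S$ for some $\sigma\in\cR$. By Proposition \ref{key}, $\|\phi\mathbf 1_S\|_M\le CL$. The
integrand in $\|\phi\|_M$ is monotone in $\la$, and each finite lower Riemann sum can be approximated using a single finite set $S$.
Hence $\|\phi\|_M=\sup_S\|\phi\mathbf 1_S\|_M\le CL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}\,{\rm(b)}]
If $\phi$ is unbounded, choose $\z_j$ with $\phi(\z_j)\ge2^j$ and $1-|\z_j|\le2^{-j}$. The Blaschke product $B$ with zeros of
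multiplicity $\lceil2^{-j}/(1-|\z_j|)\rceil$ at $\z_j$ converges, and $f=B/|B(0)|$ has the required property.

Let $\phi$ be bounded. By (a), there are $f_j\in\cA_{K_j}(M)$ with $\sum_{Z(f_j)}\phi(\z)\log(1/|\z|)\ge2^jK_j$. Let $\mu$ be the sum
over $j\ge1$ of the counting measures of $Z(f_j)$, multiplied by $2^{-j}K_j^{-1}$. Then, by Theorem \ref{th1},
\begin{equation}\label{mu}
\int\phi(\z)\log\frac1{|\z|}\,d\mu=\infty,\qquad\int_X\log\frac1{|\z|}\,d\mu\le C\Cp(X)\quad\text{for all }X.
\end{equation}
We have to replace $\mu$ by a measure with integer masses.

Let $I$ run over the half-open dyadic arcs with $m(I)\le1/2$. Put
$$
W_I:=\{z:z/|z|\in I,\ m(I)/2<1-|z|\le m(I)\},\qquad\mu_I:=\mu(W_I).
$$
Pick $\z_I\in W_I$ with $\phi(\z_I)\ge\frac12\sup_{W_I}\phi$. Disks $|z|\le s<1$ have finite capacity, so \eqref{mu} shows that
$\mu_I<\infty$ and $\sum_I\mu_Im(I)\phi(\z_I)=\infty$. Let
$$
\Sigma_I:=\sum_{J\supseteq I}\mu_J,\qquad\Delta_I:=(\Sigma_I-\mu_I,\Sigma_I],\qquad g(s):=\sum_{I:\ s\in\Delta_I}m(I)\phi(\z_I).
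$$
Distinct nested arcs have disjoint intervals $\Delta_I$, so $g\le\sup\phi$. On the other hand, $\int_0^\infty g\,ds=\infty$. Hence there
are $s_k\in(k,k+1]$, $k\ge0$, with $\sum_kg(s_k)=\infty$. Let $Z$ consist of the points $\z_I$, taken with multiplicities
$n_I:=\#\{k:s_k\in\Delta_I\}$. Then $\sum_{\z\in Z}\phi(\z)(1-|\z|)=\infty$, and
\begin{equation}\label{ray}
\sum_{J\supseteq I}n_J=\#\{k:s_k\le\Sigma_I\}\le\sum_{J\supseteq I}\mu_J+1.
\end{equation}

It remains to verify condition (iii) of Theorem \ref{th1}. Let $S$ be a finite non-empty subsequence of $Z$. Let $\mathcal T$ be the
family of arcs $J$ containing some $I$ with $\z_I\in S$, and let $X=\bigcup_{J\in\mathcal T}W_J$. For each $t\in\T$, apply \eqref{ray}
to the smallest arc of $\mathcal T$ containing $t$, if there is one, and integrate in $t$. Together with \eqref{mu}, this gives
$$
\sum_{\z\in S}\log\frac1{|\z|}\le2\sum_{J\in\mathcal T}m(J)n_J\le2\sum_{J\in\mathcal T}m(J)\mu_J+2\le C\Cp(X)+2.
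$$
If $z\in W_J$ and $I\subset J$, then $|t-\z_I|\le C|t-z|$ on $\T$. Hence
$$
\frac{P[\rho](z)}{1-|z|}\le C\,\frac{P[\rho](\z_I)}{1-|\z_I|},
$$
and $\Cp(X)\le C\Cp(S)$ by \eqref{scale}. Since $\Cp(S)\ge M(0)/A$, condition (iii) holds for some $K$.
\end{proof}

\subsection{Regular weights and power weights}\label{s33}

From now on, constants may also depend on the parameters of the weights.

\begin{proof}[Proof of Theorem \ref{th2}\,{\rm(c)}]
The function $\phi$ satisfies \eqref{M1}, and for some $\kappa_1\ge\delta$
\begin{equation}\label{reg}
c(s/y)^{\kappa_1}\phi(t,y)\le\phi(t,s)\le C(s/y)^\delta\phi(t,y),\qquad0<s\le y\le1.
\end{equation}
The integral in (c) is comparable to $\mathcal I:=\int_\T\int_0^1\phi(t,y)M(t,y)\,y^{-1}dy\,dm(t)$.

For the lower bound, consider the points $z_{k,j}=(1-2^{-k})\exp(2\pi ij2^{-k})$, where $k\ge1$ and $0\le j<2^k$. Those with
$2^i<\phi(z_{k,j})\le2^{i+1}$ have arcs $I(z_{k,j})$ of bounded overlap. Indeed, if two of these arcs meet, then by \eqref{M1} and
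\eqref{reg} their indices $k$ differ by a bounded amount. So \eqref{lower} gives
$$
\|\phi\|_M\ge\sum_{i\in\mathbb Z}2^{i-1}\Cp\{\phi>2^i\}\ge c\sum_{k,j}2^{-k}\phi(z_{k,j})M(z_{k,j})\ge c\,\mathcal I.
$$

For the upper bound, put $\phi_*(t,y):=\int_0^y\phi(t,s)\,ds/s\asymp\phi(t,y)$. For $0<\la\le\la_0:=\inf_t\phi_*(t,1)$ define
$\varrho_\la(t)$ by $\phi_*(t,\varrho_\la(t))=\la$. A change of variable shows that
$\int_0^{\la_0}\cE(\varrho_\la)\,d\la\le\mathcal I$. Note that $\sup\phi\le C\la_0$.

Let $\z=(1-y)t_0$ and $\phi(\z)>\la$. For $t\in\T$ put
$$
D=\min(1,y+|t-t_0|),\qquad\beta=\delta/\kappa_1,\qquad s=D(y/D)^\beta.
$$
By \eqref{reg} and \eqref{M1},
$$
\phi_*(t,s)\ge c(y/D)^\delta\phi(t_0,D)\ge c\phi(\z).
$$
So $\varrho_{c_3\la}(t)\le s$ for a small constant $c_3$, and
$$
P[\varrho_{c_3\la}](\z)\le Cy^{1+\beta}\int_\T D^{-1-\beta}\,dm(t)\le Cy.
$$
By \eqref{scale}, $\Cp\{\phi>\la\}\le C\cE(\varrho_{c_3\la})$ for $\la<\sup\phi$. Hence $\|\phi\|_M\le C\mathcal I$.
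\end{proof}

\begin{lemma}\label{power}
Let $M_0$ be as in \eqref{grow}, with $p\ge0$. Then $M=1+M_0$ is an admissible majorant. For each $f\in\cA_K(M)$ there is
$f_0\in\cA_{CK}(M_0)$ with $Z(f_0)=Z(f)$.
\end{lemma}

\begin{proof}
Property \eqref{M1} is clear. Given $t\in\T$, let $E_j$ be the set nearest to $t$, and let $d=d(t,E_j)$. Since
$d((1-y)t,E_j)\asymp y+d$ and the other sets are far from $t$,
\begin{equation}\label{near}
M_0(t,y)\asymp y^{-p}(y+d)^{r_j}.
\end{equation}
If $r_j\le p$, the right-hand side is non-increasing in $y$. If $r_j>p$, then $1+M_0(t,y)\asymp1+y^{-p}d^{r_j}$, which is also
non-increasing. This proves \eqref{M2}.

Next, choose a continuous function on $\T$ with mean zero that equals $-2$ on $\bigcup E_j$. Let $h$ be its Poisson integral. Near
$\bigcup E_j$ we have $1+h\le0$, and away from this set $M_0\ge c$. Hence $1+h\le CM_0$ on $\D$, and we may take
$f_0=fe^{K(h+i\tilde h)}$.
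\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Put $M=1+M_0$ and $\phi(z)=(1-|z|)^a\prod_jd^{-b_j}(z,E_j)$. By Lemma \ref{power} and Theorem \ref{th2}(a),(b), inequality
\eqref{btc} holds if $\|\phi\|_M<\infty$, and otherwise the series diverges for some $f$ satisfying \eqref{grow}. Non-empty sets
have capacity bounded below, so $\|\phi\|_M<\infty$ forces $\phi$ to be bounded. Hence \eqref{btc} requires
\begin{equation}\label{bdd}
a\ge0,\qquad b_j\le a\quad\text{for all }j.
\end{equation}

(a) Choose $\delta>0$ with $a-\delta\ge\max(0,b_1,\dots,b_\nu)$. The argument following \eqref{near} shows that
$(1-|z|)^\delta/\phi$ is admissible. Since $\phi\le C(1-|z|)^\delta$, the function $\phi/(1-|z|)$ is integrable. So the integral in
Theorem \ref{th2}(c) converges exactly when \eqref{test} holds.

(b) Write $\alpha_j=\alpha(E_j)$ and $\ell_j(x)=m\{t:d(t,E_j)<x\}$. We have $b_j<a$, $r_j-b_j\ge-\alpha_j$, and
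$\ell_j(x)\le Cx^{\alpha_j-\ep/2}$. Splitting $\T$ according to the size of $d(t,E_j)$, we get
$$
\int_\T\bigl(y+d(t,E_j)\bigr)^{-\alpha_j}dm(t)\le Cy^{-\ep/2}.
$$
As the sets $E_j$ are disjoint, the integral in \eqref{test} is at most $C\int_0^1y^{\ep/2-1}dy$.

Now increase one exponent $b_j$. If $b_j>p$, then \eqref{bdd} fails for small $\ep$. Otherwise $r_j+\alpha_j<b_j\le p$, and (a)
applies. For small $x$, the region $x/2<y<x$, $d(t,E_j)<x$ contributes at least $cx^{\ep+r_j-b_j}\ell_j(x)$ to \eqref{test}. So
convergence implies $\alpha_j\ge b_j-r_j-\ep$, which is false for small $\ep$.

(c) \emph{Necessity.} Assume that $\|\phi\|_M<\infty$, so that \eqref{bdd} holds. Fix a closed arc disjoint from $\bigcup E_j$. Over
it take $\asymp2^k$ equally spaced points with $1-|z|=2^{-k}$. By \eqref{lower},
$$
\Cp\{\phi>c2^{-ka}\}\ge c2^{kp}\qquad\text{for all }k.
$$
This is compatible with $\|\phi\|_M<\infty$ only if $a>p$. Next, let $\xi\in E_j$ and $z_k=(1-2^{-k-2})\,\xi\exp(i2^{-k})$, with $k$
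large. The arcs $I(z_k)$ have bounded overlap, and $d(z_k,E_j)\asymp2^{-k}$. Applying \eqref{lower} to each level set of $\phi$, we get
$$
\|\phi\|_M\ge c\sum_k\phi(z_k)(1-|z_k|)M(z_k)\ge c\sum_k2^{-k(a-b_j+1+r_j-p)}.
$$
Hence $b_j<a-p+r_j+1$.

\emph{Sufficiency.} If all $b_j<a$, then \eqref{test} holds, as one sees in polar coordinates at each point of $\bigcup E_j$. In
general, let $\ep_0\le1/4$ be such that the mutual distances of the sets $E_j$ are at least $4\ep_0$. The case just treated, with
the exponents $b_j=a$ replaced by $a-1$, bounds the sum over the zeros that are $\ep_0$-far from all $E_j$ with $b_j=a$.

So fix $j$ with $b_j=a$. Then $r_j+1>p$. Put $d(z)=d(z,E_j)$ and $\phi_j=\phi\mathbf 1_{\{d<\ep_0\}}$. It suffices to show that
$\|\phi_j\|_M<\infty$. We have $\phi_j\le C((1-|z|)/d)^a\le C$. Choose $\beta\in(0,1)$ with $p\beta<r_j+1-p$. For $0<s<1$ let
$$
\rho(t)=s\,d(t)^{1+\beta}\quad\text{if }\ 0<d(t)<2\ep_0,\qquad\rho(t)=1\quad\text{otherwise}.
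$$
If $d(\z)<\ep_0$ and $1-|\z|>s\,d(\z)$, then the inequality $d(t)\le d(\z)+|t-\z|$ gives
$$
P[\rho](\z)\le C(1-|\z|)+Cs\,d(\z)+C\int_\T P(\z,t)\,|t-\z|^{1+\beta}dm(t)\le C(1-|\z|).
$$
Also, by \eqref{near},
$$
\cE(\rho)\le C+Cs^{-p}\int_\T d(t)^{r_j-p(1+\beta)}dm(t)\le Cs^{-p}.
$$
By \eqref{scale}, $\Cp\{\phi_j>\la\}\le C\la^{-p/a}$. Since $\phi_j$ is bounded and $a>p$, we get $\|\phi_j\|_M<\infty$.
\end{proof}

\section{Some further consequences}\label{s4}

\subsection{Radial growth}

\begin{proof}[Proof of Corollary \ref{radial}]
Let $M=(1-|z|)^{-p}$ and $\theta=p/(p+1)$. For $s\ge0$,
$$
K^{1-\theta}s^\theta\le\inf_{0<y\le1}(Ky^{-p}+ys)\le2K+2K^{1-\theta}s^\theta.
$$
Put $\Sigma=\sum_{\z\in S}(1-|\z|)$. If $Z$ is a zero set, then Theorem \ref{th1}(ii) gives $\Sigma\le C+C\int|B_S'|^\theta dm$. Since
$|B_S'|\ge\Sigma/2$ on $\T$, the integral is at least $\frac12\min(\Sigma,1)$, and \eqref{rad} follows.

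Conversely, \eqref{rad} applied to $k$ points in $|z|\le1/2$ gives $k\le Ck^\theta$. So there are only finitely many such points, and
$\log(1/|\z|)\le C(1-|\z|)$ on $Z$. Therefore (ii) holds for large $K$.
\end{proof}

Several classical facts follow quickly from \eqref{rad}. If $S$ consists of $k$ points in the disk $|\z-z|\le y/2$, $y=1-|z|$, then
$(ky)^{1-\theta}\le C\int_\T|t-z|^{-2\theta}dm(t)$. That is,
$$
k\le Cy^{-p}\quad(p>1),\qquad k\le Cy^{-1}\log^2(e/y)\quad(p=1),\qquad k\le Cy^{-1}\quad(p<1).
$$
Conversely, suppose that $k\le Cy^{-p}$ for all such disks. Then the number of $\z\in S$ with $t\in I(\z)$ and
$2^{-j-1}<1-|\z|\le2^{-j}$ is at most $C\min(2^{jp},2^{-j}|B_S'(t)|)$. Summing over $j$ and integrating in $t$, we obtain \eqref{rad}.
For $p>1$ this recovers Shamoyan's description \cite{Sh}. For $p<1$ and $S\subset(0,1)$ we have $|B_S'(t)|\le C\Sigma|t-1|^{-2}$ and
$2\theta<1$. So the zeros on a radius satisfy the Blaschke condition, in agreement with the theorem of Hayman and Korenblum
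\cite{HK}.

\subsection{The upper half-plane}

We record the form of Theorem \ref{th3}(c) used in spectral problems. For $p>0$ it gives the exact range of exponents in the
inequality of \cite[Theorem 4.4]{BGK2}.

\begin{corollary}
Let $x_1,\dots,x_\nu$ be distinct real numbers, $p>0$, and $s,r_j\in\R$. Consider the analytic functions $g$ on the upper half-plane
with $|g(i)|=1$ and
$$
\log|g(w)|\le K\,\frac{(1+|w|)^s}{(\operatorname{Im}w)^p}\prod_{j=1}^\nu|w-x_j|^{r_j}.
$$
The inequality
$$
\sum_{\z\in Z(g)}\frac{(\operatorname{Im}\z)^{a+1}}{(1+|\z|)^{b}\prod_{j=1}^\nu|\z-x_j|^{b_j}}\le CK
$$
holds with $C$ independent of $g$ and $K$ if and only if $a>p$, $b_j\le a$ and $b_j<a-p+r_j+1$ for all $j$, and
$$
b+\sum_jb_j\ge a+2,\qquad b+\sum_jb_j>a-p+1+s+\sum_jr_j.
$$
\end{corollary}

\begin{proof}
Let $z=(w-i)/(w+i)$, and let $\xi_j$ be the image of $x_j$. Then
$$
\operatorname{Im}w\asymp\frac{1-|z|}{|1-z|^2},\qquad1+|w|\asymp\frac1{|1-z|},\qquad|w-x_j|\asymp\frac{|z-\xi_j|}{|1-z|}.
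$$
Apply Theorem \ref{th3}(c) to the points $\xi_j$ and the point $1$. The exponents at $1$ are $r_0=2p-s-\sum_jr_j$ and
$b_0=2a+2-b-\sum_jb_j$.
\end{proof}

\end{document}
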